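\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bdy}{\partial}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Homeo}{\operatorname{Homeo}}

\title{From random walks to taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
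\subjclass[2020]{57K30, 57R30, 60B15}
\keywords{taut foliations, circle actions, laminations, random Heegaard splittings, Thurston norm}

\begin{document}

\begin{abstract}
Veering triangulations, pseudo-Anosov flows, and taut foliations all give actions of three-manifold groups on the circle.
Some closed hyperbolic three-manifolds have no such action.
We show that these manifolds are the exception.

In every genus $g \geq 2$, a random Heegaard splitting has a co-oriented taut foliation.
The probability of failure decays exponentially in the length of the random walk.
Thus a random three-manifold contains essential laminations, is not an L-space, and has a fundamental group that acts faithfully on the circle.

The main step is a Dehn filling theorem whose constants depend only on the genus and on the size of one cohomology class.
We bound that size using products of random symplectic matrices.
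\end{abstract}

\maketitle

\section{Introduction}

Frankel, Schleimer, and Segerman~\cite{FSS} construct, from a veering triangulation, a circle with an action of the fundamental group and a pair of invariant laminations.
Their aim is a combinatorial classification of pseudo-Anosov flows without perfect fits.
Thurston's universal circle~\cite{CD} and Calegari's laminations~\cite{Cal06} are the corresponding objects for a taut foliation.
The classification has since advanced considerably:
a closed hyperbolic three-manifold carries only finitely many pseudo-Anosov flows~\cite{BTZ, GL}.

These theories take the triangulation, flow, or foliation as given.
However, there are closed hyperbolic three-manifolds with no taut foliation~\cite{RSS}, with no faithful circle action~\cite{CD}, and with no essential lamination~\cite{Fen}.
So one wants to know whether the theories describe a typical three-manifold or only a special class.
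We settle this for taut foliations, and hence for circle actions and laminations.

\subsection{Random three-manifolds}
\label{Sec:Random}

We use the model of Dunfield and Thurston~\cite{DT}.
Fix a closed, oriented surface $\Sigma$ of genus $g \geq 2$.
Fix handlebodies $H^-$ and $H^+$, one on each side of $\Sigma$, with boundaries identified with $\Sigma$.
For a handlebody $H$ and a mapping class $f \in \Mod(\Sigma)$, let $fH$ be the handlebody whose meridians are the images under $f$ of those of $H$.
Set
\[
M_f = H^- \cup_\Sigma fH^+ .
\]
Suppose that $\nu$ is a probability measure on $\Mod(\Sigma)$.
Let $s_1, s_2, \ldots$ be independent samples from $\nu$.
The \emph{random walk} is $f_N = s_1 s_2 \cdots s_N$.

\begin{theorem}
\label{Thm:Main}
Suppose that $\nu$ has finite support, and that this support generates $\Mod(\Sigma)$ as a semigroup.
Then there is $c > 0$ so that, for all large $N$, the manifold $M_{f_N}$ has a co-oriented taut foliation with probability at least $1 - e^{-cN}$.
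\end{theorem}

By the Borel--Cantelli lemma, almost surely only finitely many of the manifolds $M_{f_N}$ fail to have such a foliation.

\begin{corollary}
\label{Cor:Main}
With probability tending to one, $M = M_{f_N}$ has the following properties.
\begin{enumerate}
\item The group $\pi_1(M)$ acts faithfully on the circle. Its commutator subgroup is left-orderable.
\item $M$ carries either an Anosov flow or a pair of very full genuine laminations.
\item $M$ is not an L-space.
\end{enumerate}
\end{corollary}

In particular, the equivalence between having a taut foliation and not being an L-space, predicted by the L-space conjecture~\cite{BGW, Juh}, holds generically.
Our method also applies to random links.

\begin{corollary}
\label{Cor:Plats}
Fix $n \geq 3$ and a finitely supported measure whose support generates the braid group $B_{2n}$ as a semigroup.
With probability tending to one exponentially fast, the double branched cover of the plat closure of a random braid has a co-oriented taut foliation.
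When it does, the link is not quasi-alternating.
\end{corollary}

We do not prove that $M$ carries a pseudo-Anosov flow, or that $\pi_1(M)$ itself is left-orderable.
See Section~\ref{Sec:Questions}.

\subsection{Previous work}

Gabai~\cite{Gab83} constructs taut foliations in all irreducible three-manifolds with positive first Betti number.
A random Heegaard splitting is a rational homology sphere~\cite{DT}, so his theorem does not apply.
Small examples give little guidance:
in Dunfield's census of hyperbolic rational homology spheres~\cite{Dun}, nearly half are L-spaces.
We know of no earlier proof that the probability in Theorem~\ref{Thm:Main} is even bounded away from zero.

The closest results concern Dehn filling.
Roberts~\cite{Rob} foliates all fillings of a fibred knot in an explicit interval about the longitude.
Kalelkar and Roberts~\cite{KR15} obtain a neighbourhood of the fibre's multi-slope for fibred links.
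Li and Roberts~\cite{LR} obtain an interval about the longitude for every non-trivial knot in $S^3$.
Their interval depends on the knot.

A random word of length $N$ contains Dehn twists to powers of order $\log N$.
So $M_{f_N}$ is a filling of a link exterior along slopes close to longitudes.
However, that exterior need not be fibred, and its complexity grows with $N$.
Thus we need a filling theorem which is uniform in the exterior.

Two of our tools are classical.
Adding many copies of one surface to another is Gabai's spiralling construction~\cite{Gab83}.
Using a handle in a leaf to alter boundary holonomy is the commutator trick; see~\cite{EHN, Gab87, Gab92}.
The new point is that the Thurston norm of one class controls how much spiralling is needed, and that this norm stays bounded along a random walk.

\subsection{Outline}

In Section~\ref{Sec:Spirals} we consider a link exterior $X$ containing a planar surface which is homologically a fibre.
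We call this a \emph{page}.
A \emph{tilt} is a cohomology class with prescribed non-zero values on the boundary of the page.
Here is the filling theorem; the terms are defined in Section~\ref{Sec:Pages}.

\medskip
\noindent\textbf{Theorem~\ref{Thm:Filling}.}
\emph{Suppose that $X$ has a framed page and a tilt of size at most $C$.
Suppose that $J \geq 400gC$.
Then the Dehn filling $X(J)$ has a co-oriented taut foliation.}
\medskip

To prove it we build a norm-minimising surface which spirals many times around the page.
Inside of the spiral we find \emph{boxes}: stacks of parallel handles attached to $\bdy X$.
In Section~\ref{Sec:Foliations} we foliate the complement of the boxes using Gabai's theorem.
We then foliate the boxes so as to close up every boundary leaf along the filling slope.

In Section~\ref{Sec:Handlebodies} we find pages and tilts in Heegaard splittings.
A tilt is small when it decays exponentially as it is carried along the gluing word towards either handlebody.
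In Section~\ref{Sec:Walks} we show that this happens at most positions of a random word, and we deduce Theorem~\ref{Thm:Main}.

Throughout, foliations are $C^0$; their leaves can be made smooth~\cite{Cal01}.
A foliation of a closed manifold is \emph{taut} if every leaf meets a closed transversal.

\section{Spirals}
\label{Sec:Spirals}

We fix the weights
\[
w_0 = -g, \qquad w_1 = \cdots = w_g = 1 .
\]
Note that these sum to zero.

\subsection{Pages and tilts}
\label{Sec:Pages}

Suppose that $X$ is a compact, connected, oriented, irreducible three-manifold whose boundary consists of tori $T_0, \ldots, T_g$.
Since there is more than one, they are incompressible.
We identify $H^1(X)$ with $H_2(X, \bdy X)$.
We write $x$ for the Thurston norm.

\begin{definition}
A \emph{page} is a properly embedded, connected, oriented, planar surface $R \subset X$ with the following properties.
\begin{itemize}
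\item $R$ meets each $T_i$ in a single essential curve $\lambda_i$, oriented as part of $\bdy R$.
\item The manifold obtained by cutting $X$ along $R$ is a \emph{rational homology product}: the inclusion of either copy of $R$ is an isomorphism on rational homology.
\end{itemize}
We write $\rho \in H^1(X; \ZZ)$ for the class dual to $R$.
A \emph{framing} is a choice of oriented curves $\mu_i \subset T_i$ with $\rho(\mu_i) = 1$.
\end{definition}

\begin{definition}
Suppose that $C$ is a positive integer.
A class $\theta \in H^1(X; \QQ)$ is a \emph{tilt of size at most $C$} if $x(\theta) \leq C$ and, for all $i$,
\[
\theta(\lambda_i) = w_i \quad \text{and} \quad |\theta(\mu_i)| \leq C .
\]
\end{definition}

For an integer $J$, let $X(J)$ be the Dehn filling of $X$ along the slopes
\[
\alpha_0 = \mu_0 + J\lambda_0 \quad \text{and} \quad \alpha_i = \mu_i - gJ\lambda_i \quad (1 \leq i \leq g).
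\]

\begin{theorem}
\label{Thm:Filling}
Suppose that $X$ has a framed page and a tilt of size at most $C$.
Suppose that $J \geq 400gC$.
Then the Dehn filling $X(J)$ has a co-oriented taut foliation.
\end{theorem}

The proof occupies this section and the next.
We fix $X$, $R$, $\theta$, $C$, and $J$ as in the statement.
Set $m = gJ$ and $D = m - 2C$.
Since $\alpha_i = \mu_i - (m/w_i)\lambda_i$, we have
\begin{equation}
\label{Eq:Error}
(\theta + m\rho)(\alpha_i) = \theta(\mu_i).
\end{equation}

\begin{lemma}
\label{Lem:Page}
The page $R$ is incompressible and $x(\rho) = -\chi(R) = g - 1$.
Any closed oriented surface disjoint from $R$ is trivial in $H_2(X, \bdy X; \QQ)$.
\end{lemma}

\begin{proof}
In a planar surface, every essential simple closed curve is non-zero in rational homology.
Thus the first and last claims follow from the homology product condition.

The infinite cyclic cover of $X$ dual to $\rho$ is a chain of rational homology products.
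So its first Betti number equals $b_1(R) = g$.
McMullen~\cite[Proposition~6.1]{McM} shows that, for a primitive class whose cyclic cover has finite first Betti number $b$, there is a connected norm-minimising surface with first Betti number at least $b$.
Here that surface has boundary.
Thus $x(\rho) \geq g - 1$.
\end{proof}

The next lemma is the source of uniformity in Theorem~\ref{Thm:Filling}.

\begin{lemma}
\label{Lem:Linear}
$x(\theta + m\rho) = x(\theta + 2C\rho) + D\,x(\rho)$.
\end{lemma}

\begin{proof}
The Thurston norm is the maximum of finitely many integral linear functionals~\cite{Thu}.
So $t \mapsto x(\theta + t\rho)$ is convex and piecewise linear, with integer slopes.
Its final slope is $x(\rho)$.

Suppose that the slope is less than $x(\rho)$ immediately before some $t > 0$.
Then the slope is at most $x(\rho) - 1$ throughout $[0, t]$.
Together with the triangle inequality this gives
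\[
t\,x(\rho) - C \;\leq\; x(\theta + t\rho) \;\leq\; C + t\,x(\rho) - t .
\]
Thus $t \leq 2C$.
So the slope equals $x(\rho)$ on $[2C, \infty)$.
\end{proof}

\subsection{Building the spiral}

Fix a positive multiple $K$ of four so that $K\theta$ is integral.
We have no control over $K$; none of our bounds will involve it.

\begin{lemma}
\label{Lem:Position}
There is an incompressible, norm-minimising surface $S$, dual to $K(\theta + 2C\rho)$, with the following properties.
\begin{enumerate}
\item Every component of $S$ has boundary, and every boundary curve is essential in $\bdy X$.
\item $\bdy S$ crosses $\lambda_i$ exactly $K|w_i|$ times, always with the same sign.
\item $\calA = S \cap R$ consists of $gK$ arcs. Each joins $\lambda_0$ to some $\lambda_i$ with $i \geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an incompressible, norm-minimising representative, without spheres, whose boundary curves on each torus are essential and coherently oriented.
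Isotope its boundary to meet $\bdy R$ minimally.
This gives (2).

Every arc of $S \cap R$ joins intersection points of opposite signs.
So it joins $\lambda_0$ to another $\lambda_i$.
Since $R$ and $S$ are incompressible and $X$ is irreducible, we may remove all closed curves of intersection that are inessential in $R$.
An essential closed curve in $R$ separates $\lambda_0$ from some $\lambda_i$.
It would therefore cross an arc of $S \cap R$, which is impossible.
This gives (3).

Any closed components of $S$ are now disjoint from $R$.
By Lemma~\ref{Lem:Page} we may discard them.
\end{proof}

Choose a product neighbourhood $R \times [0, D]$ of the page, meeting $S$ in $\calA \times [0, D]$.
We call the second coordinate $z$ the \emph{height}.
It increases along the co-orientation of $R$.
Choose a smooth map $h \colon R \to \RR/K^{-1}\ZZ$ as follows.
\begin{itemize}
\item Outside of a thin neighbourhood of $\calA$, it has constant value $1/(2K)$.
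\item As we cross an arc of $\calA$ along the co-orientation of $S$, it increases monotonically once around the circle.
\item $h^{-1}(0) = \calA$, and zero is a regular value.
\end{itemize}
The period of $dh$ along $\lambda_i$ is $w_i$.

\begin{definition}
The \emph{spiral} $S_m$ is obtained from $S$ by replacing $\calA \times [0, D]$ with
\[
\{ (p, z) \in R \times [0, D] \mid h(p) + z = 0 \text{ in } \RR/K^{-1}\ZZ \} .
\]
That is, $S_m$ is the oriented sum of $S$ and $KD$ parallel copies of $R$.
\end{definition}

\begin{lemma}
\label{Lem:Spiral}
The spiral is dual to $K(\theta + m\rho)$.
It is norm-minimising and incompressible.
Every component meets $\bdy X$, and $S_m \cup \bdy X$ is connected.
The curves of $\bdy S_m$ cross each $\lambda_i$ with a constant sign.
\end{lemma}

\begin{proof}
The class, and the behaviour on the boundary, follow from the construction.
Every piece of $S - \calA$ and of $R - \calA$ meets $\bdy X$, so every component of $S_m$ does.
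The arcs of $\calA$ join $T_0$ to all of the other tori.

The boundary curves of $S_m$ are essential, so no component is a disk.
Thus by Lemmas~\ref{Lem:Page} and~\ref{Lem:Linear} we have
\[
-\chi(S_m) = -\chi(S) - KD\,\chi(R) = K\,x(\theta + m\rho).
\]
So $S_m$ is norm-minimising.
A compression would raise the Euler characteristic by two without producing a sphere or a disk.
This is impossible.
\end{proof}

\subsection{Boxes}

\begin{definition}
A \emph{box} is an embedded product $B = Q \times I \subset X$ as follows.
\begin{itemize}
\item $Q$ is a one-holed torus and $I$ is a closed interval.
\item $B \cap \bdy X = b \times I$ for an arc $b \subset \bdy Q$.
\item $B \cap S_m = Q \times Z$ for a finite set $Z \subset I$ containing both endpoints.
\end{itemize}
We call $b \times I$ the \emph{door} of $B$.
Let $b'$ be the closure of $\bdy Q - b$.
We call $b' \times I$ the \emph{wall} of $B$.
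\end{definition}

Let $\hat{R} \to R$ be the infinite cyclic cover determined by $dh$.
The map $h$ lifts to a function $\hat{h} \colon \hat{R} \to \RR$, unique up to adding an element of $K^{-1}\ZZ$.
The generator of the deck group increases $\hat{h}$ by one.
Since no $w_i$ is zero, every component of $\bdy \hat{R}$ is a line.

\begin{lemma}
\label{Lem:Handle}
We may choose $\hat{h}$, and one-holed tori $Q_0, \ldots, Q_g \subset \hat{R}$, so that
\begin{enumerate}
\item $Q_i$ meets $\bdy \hat{R}$ in a single arc $b_i$, lying over $\lambda_i$, and
\item $0 \leq \hat{h} \leq g + 4$ on every $Q_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $i \geq 1$ choose an arc $a_i$ of $\calA$ meeting $\lambda_i$.
Cutting $R$ along $a_1, \ldots, a_g$ gives a disk $\Delta$.
The class dual to these arcs takes the value $w_i$ on $\lambda_i$, so it is the class of $dh$.
Thus $\hat{R}$ is a chain of copies $(\Delta_j)_{j \in \ZZ}$ of $\Delta$.
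The positive side $a_i^+$ of $a_i$ in $\Delta_j$ is glued to its negative side $a_i^-$ in $\Delta_{j+1}$.

Up to reversal, the sides $a_1^-, a_1^+, a_2^-, a_2^+$ appear around $\bdy \Delta$ in that cyclic order.
This is because the arcs are coherently co-oriented along $\lambda_0$.
Consider the loop in $\Delta_0 \cup \Delta_1$ which crosses from one disk to the other over $a_1$ and returns over $a_2$.
It meets its translate in $\Delta_1 \cup \Delta_2$ exactly once.
So $\Delta_0 \cup \Delta_1 \cup \Delta_2$ contains a handle.
Joining this handle by a band to a boundary arc lying over $\lambda_i$ gives $Q_i$.

Any two points of $\Delta$ are joined by a path crossing each of the $gK$ arcs of $\calA$ at most once.
So $\hat{h}$ varies by at most $g + 1$ on $\Delta_0$, and by at most $g + 3$ on $\Delta_0 \cup \Delta_1 \cup \Delta_2$.
Adding a constant to $\hat{h}$ gives (2).
\end{proof}

\begin{lemma}
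\label{Lem:Box}
Suppose that $u \in \frac{1}{4}\ZZ$ and $g + 5 \leq u \leq D - 1$.
For $\hat{p} \in \hat{R}$ write $p$ for its image in $R$.
Then
\[
B(i, u) = \{ (p,\, t - \hat{h}(\hat{p})) \mid \hat{p} \in Q_i,\ u \leq t \leq u + 1/2 \}
\]
is a box with its door on $T_i$.
Its heights lie in $[u - g - 4,\, u + 1/2]$.
\end{lemma}

\begin{proof}
If $(\hat{p}, t)$ and $(\hat{p}', t')$ have the same image, then $\hat{p}$ and $\hat{p}'$ differ by the $(t' - t)$th power of the deck generator.
Since $|t' - t| \leq 1/2$, the two pairs are equal.
So the product is embedded.
It meets $S_m$ exactly where $t \in K^{-1}\ZZ$.
This includes both endpoints, as four divides $K$.
The bound on heights follows from Lemma~\ref{Lem:Handle}.
\end{proof}

\section{Foliations}
\label{Sec:Foliations}

\subsection{Outside of the boxes}

Recall that a sutured manifold $(Y, \gamma)$ is \emph{taut} if $Y$ is irreducible and $R(\gamma)$ is incompressible and norm-minimising in $H_2(Y, \gamma)$.
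We use the following results of Gabai~\cite[Lemma~3.12, Theorems~4.2 and~5.1]{Gab83}.

\begin{theorem}
\label{Thm:Gabai}
Suppose that $(Y, \gamma)$ is taut, that $\gamma$ is a union of annuli, and that every component of $Y$ meets $\gamma$.
\begin{enumerate}
\item Decomposing $(Y, \gamma)$ along product disks gives a taut sutured manifold.
\item $Y$ has a co-oriented foliation, tangent to $R(\gamma)$ and transverse to $\gamma$, with no Reeb components in $\gamma$.
Every interior leaf meets a transversal which is closed or has both endpoints in $R(\gamma)$. \qed
\end{enumerate}
\end{theorem}

\begin{lemma}
\label{Lem:Outside}
Suppose that $B_1, \ldots, B_r$ are disjoint boxes.
Then $X$ has a co-oriented foliation $\calF$, transverse to $\bdy X$, with the following properties.
\begin{enumerate}
\item $S_m$ is a union of leaves, and $\calF|\bdy X$ has no Reeb components.
\item Each box $Q \times I$ is foliated by the surfaces $Q \times \{t\}$.
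\item \label{Itm:Transversal}
Every leaf missing $S_m$ and the boxes meets a transversal which misses the interiors of the boxes and which is closed or has both endpoints on $S_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $X$ along $S_m$.
By Lemma~\ref{Lem:Spiral} the result is a taut sutured manifold, whose sutures are the annuli of $\bdy X$ cut along $\bdy S_m$.
The boxes are cut into product sutured manifolds.
Each of these is attached to the rest along a single product disk, which is part of a wall.
Remove them, to obtain $(Y, \gamma)$.
Theorem~\ref{Thm:Gabai} shows that $(Y, \gamma)$ is taut, and gives a foliation of it.

The pieces of the walls are disjoint rectangles crossing the annuli of $\gamma$.
On each annulus the foliation is a suspension.
It has an embedded transversal in every isotopy class of crossing arc, relative to endpoints:
a transversal can wind any finite number of times while it is close to a boundary leaf.
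So, after an isotopy fixing $R(\gamma)$, each of the rectangles is foliated by horizontal arcs.
Now reattach the products, with their product foliations, and reglue along $S_m$.
\end{proof}

\subsection{Inside of the boxes}

\begin{lemma}
\label{Lem:Refill}
Suppose that $B = Q \times I$ is a box.
Suppose that $\phi$ is an orientation-preserving homeomorphism of $I$.
Then $B$ has a foliation, transverse to the $I$--fibres and containing $Q \times \bdy I$, which is horizontal on the wall and has holonomy $\phi$ across the door.
Every leaf meets the door.
\end{lemma}

\begin{proof}
Choose a homeomorphism $\beta$ of $I$ with $\beta(t) > \max(t, \phi^{-1}(t))$ for all interior $t$.
Both $\beta$ and $\phi\beta$ move every interior point upwards.
So they are conjugate, and thus $\phi$ is a commutator.
Hence there is a flat $I$--bundle over $Q$ with boundary holonomy $\phi$.
Trivialise the bundle so that it is horizontal over the arc $b'$.
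Each leaf covers $Q$, so it meets the door.
\end{proof}

For a positive integer $w$, let $\Homeo_w$ be the group of orientation-preserving homeomorphisms of $\RR$ which commute with translation by $w$.

\begin{lemma}
\label{Lem:Fragment}
Suppose that $w$ and $q$ are positive integers.
Set $n = 4wq$.
Then there are $v_1, \ldots, v_n \in \frac{1}{4}\ZZ$ with the following property.
Suppose that $\phi \in \Homeo_w$ moves every point by less than $q/4$.
Then $\phi = \phi_n \circ \cdots \circ \phi_1$, where $\phi_j \in \Homeo_w$ is supported in $[v_j, v_j + 1/2] + w\ZZ$.
\end{lemma}

\begin{proof}
Subdivide the straight-line homotopy from the identity to $\phi$ into $q$ equal parts.
This writes $\phi$ as a product of $q$ elements, each moving every point by less than $1/4$.
So it suffices to treat $q = 1$.

In that case there is $\psi \in \Homeo_w$ which agrees with $\phi$ on $\frac{1}{2}\ZZ$ and fixes every point of $\frac{1}{4} + \frac{1}{2}\ZZ$.
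Then $\psi^{-1}\phi$ fixes every point of $\frac{1}{2}\ZZ$.
So it is a product of $2w$ elements of the required kind, with $v_j = 0, \frac{1}{2}, \ldots, w - \frac{1}{2}$.
Similarly, $\psi$ is a product of $2w$ elements with $v_j = \frac{1}{4}, \frac{3}{4}, \ldots, w - \frac{1}{4}$.
\end{proof}

\subsection{Closing up}

\begin{proof}[Proof of Theorem~\ref{Thm:Filling}]
We first choose the boxes.
Set $q = 4C + 5$.
For each $i$, Lemma~\ref{Lem:Fragment} with $w = |w_i|$ gives a list of $4|w_i|q$ numbers $v_j$.
Concatenating these gives a list of length $r = 8gq$.
Write $i(j)$ for the index of the torus to which the $j$th entry belongs.

Set $u_0 = 0$.
Recursively choose $u_j$ so that
\[
g + 5 \leq u_j - u_{j-1} \leq 2g + 5 \quad \text{and} \quad u_j \equiv v_j \pmod{|w_{i(j)}|} .
\]
Note that
\[
u_r + 1 \leq (2g + 6)\,r \leq 360g^2C \leq D .
\]
So Lemma~\ref{Lem:Box} gives boxes $B_j = B(i(j), u_j)$.
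Their ranges of heights are disjoint and increase with $j$.
Let $\calF$ be the foliation given by Lemma~\ref{Lem:Outside}.

\medskip
\noindent\emph{The boundary leaves.}
Fix a torus $T = T_i$, and drop the index $i$ from $\lambda$, $\mu$, $\alpha$, $w$, and $b$.
Let $\widetilde{T}$ be the universal cover.
The annulus $\lambda \times [0, D]$ lifts to a family of \emph{strips}, indexed by $\ZZ$.
The deck transformation $\lambda$ preserves each strip, while $\mu$ and $\alpha$ send each strip to the next.
Every lift of a curve of $\bdy S_m$ crosses every strip exactly once.
These lifts cut $\widetilde{T}$ into \emph{bands}.

Identify the zeroth strip with $\ell \times [0, D]$, where $\ell$ is the line of $\bdy \hat{R}$ containing $b$.
The function $\hat{h} + z$ is constant on each lift of a curve of $\bdy S_m$ in this strip.
We use this constant, which lies in $K^{-1}\ZZ$, to label the lift.
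A deck transformation $\beta$ adds $(\theta + m\rho)(\beta)$ to every label.

Let $\calL$ be the leaf space of the lift of $\calF|T$ to $\widetilde{T}$.
Since there are no Reeb components, every leaf runs the full length of a band, and $\calL$ is a line.
Extend the labelling to a homeomorphism $\calL \cong \RR$ under which $\lambda$ acts as translation by $w$.
Then $\alpha$ acts as an element of $\Homeo_{|w|}$.
By Equation~\eqref{Eq:Error} it moves every labelled point by $\theta(\mu)$.
Labelled points are $1/K$ apart.
So $\alpha$ moves every point by at most $C + 1 < q/4$.
Lemma~\ref{Lem:Fragment} now factors the action of $\alpha$ as a composition of homeomorphisms $\phi_j$, one for each $j$ with $i(j) = i$, applied in order of increasing $j$.

The lifts of the door of $B_j$ to the zeroth strip are horizontally foliated rectangles.
They meet exactly the leaves in
\[
[u_j, u_j + 1/2] + w\ZZ = [v_j, v_j + 1/2] + w\ZZ .
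\]
This set contains the support of $\phi_j$.
Using Lemma~\ref{Lem:Refill}, refoliate $B_j$ so that a leaf crossing its door in the zeroth strip, in the direction of increasing height, passes from the old leaf $y$ to the old leaf $\phi_j(y)$.
Do this for all $j$ and all tori.
Call the resulting foliation $\calF'$.

Every band meets the doors in the zeroth strip in order of increasing $j$.
So a leaf of $\calF'|T$, lifted to $\widetilde{T}$, which arrives at the zeroth strip along the old leaf $y$ arrives at the first strip along the old leaf $\alpha(y)$.
That is, the lifted leaf is invariant under $\alpha$.
We deduce that $\calF'|T$ is a foliation by circles of slope $\alpha$.

Cap off these circles, on every torus, by meridian disks.
This gives a co-oriented foliation $\calF''$ of $X(J)$.
The cores of the filling solid tori are closed transversals.

\medskip
\noindent\emph{Tautness.}
Suppose, for a contradiction, that $\calF''$ is not taut.
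Then it has a \emph{dead end}~\cite[Section~4.4]{Cal07}:
a compact submanifold $U$ whose boundary is a non-empty union of leaves, all co-oriented into $U$.
No closed transversal meets $\bdy U$.

Every leaf meeting $\bdy X$ meets a core.
By Lemma~\ref{Lem:Refill} every leaf meeting a box meets $\bdy X$.
Thus $\bdy U$ lies in the interior of $X$ and misses the boxes.
So it is a union of closed leaves of $\calF$.
By Lemma~\ref{Lem:Spiral} it is disjoint from the connected set $S_m \cup \bdy X$.
So all of $S_m$ lies on one side of $\bdy U$.

A transversal can cross $\bdy U$ at most once.
Hence $\bdy U$ meets no transversal which is closed or has both endpoints on $S_m$.
This contradicts Lemma~\ref{Lem:Outside}\eqref{Itm:Transversal}.
\end{proof}

\section{Handlebodies}
\label{Sec:Handlebodies}

We now return to the Heegaard surface $\Sigma$.
Fix disjoint curves $c_0, \ldots, c_g$ which cut $\Sigma$ into two connected planar surfaces $\Sigma_+$ and $\Sigma_-$, each meeting every $c_i$.
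Orient the $c_i$ as the boundary of $\Sigma_+$.
Write $\tau_i$ for the Dehn twist about $c_i$, and set
\[
\tau = \tau_0 \, (\tau_1 \cdots \tau_g)^{-g} .
\]
Fix a euclidean norm on $H^1(\Sigma; \RR)$.
For a handlebody $H$ with boundary $\Sigma$, we regard $H^1(H; \RR)$ as a Lagrangian subspace of $H^1(\Sigma; \RR)$.

\subsection{Tame words}

Suppose that $(s_1, \ldots, s_t)$ is a sequence of mapping classes.
Set $f_j = s_1 \cdots s_j$ and
\[
L_j = H^1(f_j^{-1}H; \RR) = f_j^* H^1(H; \RR).
\]
So $L_j = s_j^* L_{j-1}$.

\begin{definition}
\label{Def:Tame}
The sequence $(s_1, \ldots, s_t)$ is \emph{$C$--tame for $H$} if the following hold.
\begin{enumerate}
\item There is exactly one class $\theta_t \in L_t$ with $\theta_t(c_i) = w_i$ for all $i$.
\item Define $\theta_j \in L_j$, for $j < t$, by $s_{j+1}^* \theta_j = \theta_{j+1}$.
Then $\sum_{j=0}^t \|\theta_j\| \leq C$.
\end{enumerate}
\end{definition}

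Note that $\theta_t$ is rational.

\begin{theorem}
\label{Thm:Twist}
Suppose that $\calG \subset \Mod(\Sigma)$ is finite and that $C > 0$.
Then there is $J_0$ with the following property.
Suppose that $(s_1, \ldots, s_t)$ and $(s'_1, \ldots, s'_{t'})$ are sequences in $\calG$ which are $C$--tame for $H^-$ and $H^+$ respectively.
Suppose that $J \geq J_0$, and set
\[
f = (s_1 \cdots s_t) \, \tau^J \, (s'_1 \cdots s'_{t'})^{-1} .
\]
Then $M_f$ has a co-oriented taut foliation.
\end{theorem}

We emphasise that $J_0$ does not depend on $t$ or $t'$.

\subsection{Bounding the tilt}

\begin{lemma}
\label{Lem:Cocycle}
Suppose that $X$ is triangulated and that $\zeta$ is a rational simplicial one-cocycle.
For a tetrahedron $\sigma$, let $|\zeta|_\sigma$ be the largest absolute value of $\zeta$ on an edge of $\sigma$.
Then $x([\zeta]) \leq 3 \sum_\sigma |\zeta|_\sigma$.
\end{lemma}

\begin{proof}
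After scaling we may assume that $\zeta$ is integral.
Then $\zeta$ gives a map $X \to \RR/\ZZ$, affine on simplices and sending vertices to zero.
The preimage of $1/2$ is dual to $[\zeta]$.
It meets $\sigma$ in at most $|\zeta|_\sigma$ triangles and quadrilaterals.
A connected surface made of $n$ such polygons has $-\chi \leq 3n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Twist}]
Set $V = (s_1 \cdots s_t)^{-1}H^-$ and $W = (s'_1 \cdots s'_{t'})^{-1}H^+$.
Then $M_f$ is homeomorphic to $V \cup_\Sigma \tau^J W$.
Let $X$ be the exterior of the link $c_0 \cup \cdots \cup c_g$ in $V \cup_\Sigma W$.
Set $R = \Sigma_+ \cap X$.
Let $\mu_i$ be the meridian of $c_i$, oriented so that $\rho(\mu_i) = 1$.
Filling along the slopes $\mu_i + n_i\lambda_i$ inserts $\prod \tau_i^{n_i}$ into the gluing~\cite{Lic}; we choose the handedness of Dehn twists to make this so.
Thus $M_f \cong X(J)$.

We claim that $R$ is a page.
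A class on $\Sigma_+$ or on $\Sigma_-$ is determined by its values on the $c_i$.
So, by Definition~\ref{Def:Tame}(1) and a dimension count, the inclusions of $\Sigma_\pm$ into $V$ and into $W$ are isomorphisms on rational homology.
In particular the planar surfaces $\Sigma_\pm$ are incompressible in both handlebodies.
Now $X$ is the union of $V$ and $W$ along $\Sigma_+ \sqcup \Sigma_-$, so it is irreducible.
Cutting $X$ along $R$ gives $V \cup_{\Sigma_-} W$.
This is a rational homology product, proving the claim.

It remains to find a tilt whose size is bounded in terms of $\calG$ and $C$.
Let $\theta_j$ and $\theta'_j$ be the classes given by Definition~\ref{Def:Tame} for the two sequences.

Fix a triangulation $\calT$ of $\Sigma$.
Fix a linear map choosing, for each class in $H^1(\Sigma; \QQ)$, a simplicial cocycle on $\calT$.
We also fix triangulations of the following finitely many \emph{blocks}.
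\begin{itemize}
\item The handlebodies $H^-$ and $H^+$, each restricting to $\calT$ on its boundary.
\item For each $s \in \calG$, the product $\Sigma \times [0, 1]$, restricting to $\calT$ at one end and to $s\calT$ at the other.
\item The exterior $X_0$ of $\bigcup c_i \times \{0\}$ in $\Sigma \times [-1, 1]$, restricting to $\calT$ at both ends.
\end{itemize}
For each block, fix a linear map choosing a cocycle for each rational class.
By adding coboundaries we arrange that these agree with the choice on $\Sigma$ at every end.

We assemble $V$ from a copy of $H^-$ and the $t$ product blocks for $s_1, \ldots, s_t$.
The $j$th level surface carries the triangulation $f_t^{-1}f_j\calT$.
In the coordinates of that triangulation, the class $\theta_t \in H^1(V)$ is
\[
(f_t^{-1}f_j)^*\theta_t = \theta_j .
\]
We assemble $W$ in the same way.
Then $X = V \cup X_0 \cup W$ is triangulated.

The classes $\theta_t$ and $\theta'_{t'}$ agree on $\Sigma_+$ and on $\Sigma_-$.
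By the Mayer--Vietoris sequence, any pair of classes on the two ends of $X_0$ with this property extends over $X_0$.
Fix a linear choice of extension.
The chosen cocycles on the blocks now glue to give a cocycle $\zeta$ on $X$.
Set $\theta = [\zeta]$.
Then $\theta(\lambda_i) = w_i$.

On the $j$th product block of $V$, the values of $\zeta$ are at most a constant multiple of $\|\theta_j\|$.
On the block $H^-$ they are at most a constant multiple of $\|\theta_0\|$.
The same holds in $W$.
On $X_0$ the values of $\zeta$, and the numbers $|\theta(\mu_i)|$, are at most a constant multiple of $\|\theta_t\| + \|\theta'_{t'}\|$.
All of these constants depend only on the choices of blocks.
So Lemma~\ref{Lem:Cocycle} and Definition~\ref{Def:Tame}(2) show that $\theta$ is a tilt of size at most an integer $C'$ depending only on $\calG$ and $C$.
Set $J_0 = 400gC'$ and apply Theorem~\ref{Thm:Filling}.
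\end{proof}

\section{Random walks}
\label{Sec:Walks}

\begin{definition}
A probability measure $\nu$ on $\Mod(\Sigma)$ is \emph{admissible} if it has finite support, and the semigroup generated by the support is a subgroup $G$ so that
\begin{itemize}
\item $G$ contains a non-trivial power of $\tau$, and
\item the image of $G$ in $\Sp(2g, \RR)$ is Zariski dense.
\end{itemize}
\end{definition}

We say that a sequence of events, indexed by $N$, holds \emph{with exponentially high probability} if there is $c > 0$ so that the $N$th event fails with probability at most $e^{-cN}$ for all large $N$.
The following contains Theorem~\ref{Thm:Main}.

\begin{theorem}
\label{Thm:Admissible}
Suppose that $\nu$ is admissible.
Then, with exponentially high probability, $M_{f_N}$ has a co-oriented taut foliation.
\end{theorem}

\subsection{Products of random matrices}

Let $A_j = s_j^*$ be the action of the $j$th step on $H^1(\Sigma; \RR)$.
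Set $P_j = A_j \cdots A_1$.
For a Lagrangian $L$, let $\xi(L) \in \bigwedge^g H^1(\Sigma; \RR)$ be a unit volume element.
These elements span an irreducible, proximal representation $\mathbb{V}$ of $\Sp(2g, \RR)$.

We need the following standard results, due to Furstenberg, Guivarc'h--Raugi, Gol'dsheid--Margulis, and Le~Page.
See~\cite[Chapters~III and~V]{BL} and~\cite[Chapters~10 and~13]{BQ}.

\begin{theorem}
\label{Thm:Matrices}
Suppose that $\nu$ is admissible.
\begin{enumerate}
\item \label{Itm:Simple}
The top $g$ Lyapunov exponents satisfy $\chi_1 > \cdots > \chi_g > 0$.
\item \label{Itm:Deviations}
For every $\delta > 0$ there is $c > 0$ so that, for all large $j$ and all unit vectors $\xi \in \mathbb{V}$, with probability at least $1 - e^{-cj}$ we have
\[
\| P_j \xi \| \geq e^{j(\chi_1 + \cdots + \chi_g - \delta)}
\quad \text{and} \quad
\big\| \textstyle\bigwedge^{g-1} P_j \big\| \leq e^{j(\chi_1 + \cdots + \chi_{g-1} + \delta)} .
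\]
\item \label{Itm:Stationary}
The law of the point $[P_j \xi]$ of the projective space of $\mathbb{V}$ converges weakly, uniformly in $\xi$.
The limit gives no mass to any hyperplane. \qed
\end{enumerate}
\end{theorem}

\subsection{Most times are tame}

\begin{proposition}
\label{Prop:Tame}
Suppose that $\nu$ is admissible and that $H$ is a handlebody with boundary $\Sigma$.
Then there is $C$ so that the following holds with exponentially high probability.
There are at most $N/10$ times $t \in [0, N]$ for which $(s_1, \ldots, s_t)$ is not $C$--tame for $H$.
\end{proposition}

\begin{proof}
Recall that $L_t = P_t L_0$.
There are two ways for tameness to fail; we treat them in turn.

\medskip
\noindent\emph{Slow expansion.}
Suppose that $L$ is a Lagrangian.
The product of all $g$ singular values of $P_j|L$ is $\|P_j \xi(L)\|$.
The product of the largest $g - 1$ of them is at most $\|\bigwedge^{g-1} P_j\|$.
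Apply Theorem~\ref{Thm:Matrices}\eqref{Itm:Simple} and~\eqref{Itm:Deviations} with $\delta = \chi_g/3$.
We find $\kappa > 0$ and $j_0$, independent of $L$, as follows.
For all $j \geq j_0$, the smallest singular value of $P_j|L$ is less than $e^{\kappa j}$ with probability at most $e^{-\kappa j}$.

We call an interval $(a, t]$ of times \emph{slow} if $t - a \geq j_0$ and the smallest singular value of $(A_t \cdots A_{a+1})|L_a$ is less than $e^{\kappa(t - a)}$.
Given the first $a$ steps, this has conditional probability at most $e^{-\kappa(t - a)}$.
So a fixed family of disjoint intervals, of total length $n$, consists of slow intervals with probability at most $e^{-\kappa n}$.

A family of disjoint intervals in $(0, N]$, each of length at least $j_0$, is determined by two subsets of $\{0, \ldots, N\}$ of size at most $N/j_0$.
Increasing $j_0$, we may assume that there are at most $e^{\kappa N/100}$ such families, for all large $N$.
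Thus, with exponentially high probability, every family of disjoint slow intervals has total length at most $N/20$.

Let $E$ be the set of right endpoints of slow intervals in $(0, N]$.
Take a slow interval $(a, t]$ ending at the largest element of $E$.
Repeat with the largest element of $E$ which is at most $a$, and so on.
This covers $E$ by disjoint slow intervals.
So $|E| \leq N/20$ with exponentially high probability.

\medskip
\noindent\emph{Small angles.}
Let $L^c$ be the Lagrangian of classes vanishing on all of the $c_i$.
Set $\omega(L) = \|\xi(L) \wedge \xi(L^c)\|$.
This vanishes exactly when $L$ is not transverse to $L^c$.
Wedging with $\xi(L^c)$ is a non-zero linear map on $\mathbb{V}$.
So by Theorem~\ref{Thm:Matrices}\eqref{Itm:Stationary} there are $\epsilon > 0$ and $k$ so that, for every $L$, we have $\omega(P_k L) < \epsilon$ with probability at most $1/40$.

Let $E'$ be the set of times $t \in [0, N]$ with $\omega(L_t) < \epsilon$.
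Given the first $t - k$ steps, the conditional probability that $t \in E'$ is at most $1/40$.
Apply Azuma's inequality in each residue class modulo $k$.
We find that $|E'| \leq N/20$ with exponentially high probability.

\medskip
Finally, suppose that $t$ lies in neither $E$ nor $E'$.
Since $\omega(L_t) \geq \epsilon$, there is a unique class $\theta_t \in L_t$ with $\theta_t(c_i) = w_i$.
By compactness its norm is bounded in terms of $\epsilon$.
Since $t \notin E$, we have
\[
\|\theta_{t - j}\| \leq e^{-\kappa j} \|\theta_t\| \quad \text{whenever } j_0 \leq j \leq t .
\]
For $j < j_0$ the ratio $\|\theta_{t - j}\|/\|\theta_t\|$ is bounded, as $\nu$ has finite support.
Summing over $j$ gives the desired constant $C$.
\end{proof}

\subsection{Finding a twist}

\begin{proof}[Proof of Theorem~\ref{Thm:Admissible}]
Set $s'_j = s_{N + 1 - j}^{-1}$.
These are independent samples from the reflection of $\nu$, which is also admissible.
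Let $C$ be a constant for which Proposition~\ref{Prop:Tame} holds both for $(s_j)$ and $H^-$, and for $(s'_j)$ and $H^+$.
Let $\calG$ consist of the support of $\nu$ together with the inverses of its elements.
Let $J_0$ be given by Theorem~\ref{Thm:Twist}.

Choose $J \geq J_0$ so that $\tau^J$ lies in $G$.
Fix a word in the support of $\nu$, say of length $\ell$, whose product is $\tau^J$.
Let $p > 0$ be the probability that $\ell$ given consecutive steps spell this word.
We make three definitions for a time $t \in [0, N - \ell]$.
\begin{itemize}
\item It is \emph{marked} if $(s_{t+1}, \ldots, s_{t+\ell})$ is the chosen word.
\item It is \emph{wild on the left} if $(s_1, \ldots, s_t)$ is not $C$--tame for $H^-$.
\item It is \emph{wild on the right} if $(s'_1, \ldots, s'_{N - t - \ell})$ is not $C$--tame for $H^+$.
\end{itemize}
By Theorem~\ref{Thm:Twist}, it suffices to find a marked time which is wild on neither side.

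Let $I_t$ and $W_t$ be the indicators of being marked, and of being wild on the left.
Note that $W_t$ is determined by the first $t$ steps, while $I_t$ is determined by the next $\ell$.
So, as $t$ ranges over a residue class modulo $\ell$, the partial sums of $(I_t - p)W_t$ form a martingale with bounded increments.
By Azuma's inequality and Proposition~\ref{Prop:Tame}, with exponentially high probability
\[
\sum_t I_t W_t \;\leq\; p \sum_t W_t + \frac{pN}{10} \;\leq\; \frac{pN}{5} .
\]
Reversing time gives the same bound for the number of marked times that are wild on the right.
Again by Azuma's inequality, with exponentially high probability there are at least $4pN/5$ marked times.
Thus some marked time is wild on neither side.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Main}]
With probability tending to one $M$ is hyperbolic, by a theorem of Maher~\cite{Mah}, and has a co-oriented taut foliation, by Theorem~\ref{Thm:Main}.
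For any closed, orientable, hyperbolic three-manifold with such a foliation, (1) is proved by Calegari and Dunfield~\cite{CD}, following Thurston, and (2) is proved by Calegari~\cite{Cal06}.
Statement (3) is due to Ozsv\'ath and Szab\'o~\cite{OS04}, together with the extension to $C^0$ foliations by Bowden~\cite{Bow} and by Kazez and Roberts~\cite{KR17}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Plats}]
Set $g = n - 1$.
Let $\Sigma$ be the double cover of the bridge sphere, branched over the $2n$ marked points.
The standard generators $\sigma_1, \ldots, \sigma_{2n-1}$ lift to Dehn twists about a chain of curves.
The double branched cover of the plat closure of a braid is $M_f$, where $f$ is the lift of the braid and $H^\pm$ cover the two trivial tangles.

The curves corresponding to $\sigma_1, \sigma_3, \ldots, \sigma_{2n-1}$ cut $\Sigma$ into two planar surfaces.
We take these curves to be $c_0, \ldots, c_g$.
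Then $\tau$ is the lift of a braid.
The image of $B_{2n}$ in $\Sp(2g, \ZZ)$ has finite index~\cite{AC}, so it is Zariski dense.
Thus the lifted measure is admissible, and Theorem~\ref{Thm:Admissible} applies.
Finally, the double branched cover of a quasi-alternating link is an L-space~\cite{OS05}.
\end{proof}

\begin{remark}
We used only that $H^-$ and $H^+$ are irreducible and have the rational homology of a handlebody of genus $g$.
So Theorem~\ref{Thm:Admissible} holds for random gluings of any two such manifolds with boundary $\Sigma$.
\end{remark}

\section{Questions}
\label{Sec:Questions}

The complement of the spiral need not be a product.
Theorem~\ref{Thm:Gabai} foliates it regardless, but does not produce a flow.

\begin{question}
Does a random three-manifold carry a pseudo-Anosov flow without perfect fits?
That is, does the dictionary of~\cite{FSS} apply to almost all closed three-manifolds?
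\end{question}

We have no control over the Euler class of our foliations.
So we cannot lift the circle action of Corollary~\ref{Cor:Main} to the line.
This obstruction vanishes for integer homology spheres.
However, the Torelli group acts trivially on cohomology, so Proposition~\ref{Prop:Tame} fails for it.

\begin{question}
Does Theorem~\ref{Thm:Main} hold for random walks on the Torelli group?
\end{question}

\end{document}
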